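\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\WW}{\mathbb W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\wx}{\widehat x}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title{Koml\'os--Major--Tusn\'ady approximation in all dimensions\\ for statistics in geometric probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We couple vector-valued sums of exponentially stabilizing scores of a marked Poisson process on $\R^d$ with Gaussian vectors of the same covariance. The error in each direction is at most a power of $\log s$, where $s$ is the intensity. The bound does not depend on the number of components, and the covariance matrix may be singular. We deduce that a stabilizing random measure can be approximated by a Gaussian process with polylogarithmic error, uniformly over all axis-parallel boxes and in every dimension. The same method approximates the empirical process of $n$ independent points with an arbitrary law on $\R^d$ by a Brownian bridge at the rate $n^{-1/2}(\log n)^{d+3/2}$. Up to the power of the logarithm, this extends the theorems of Koml\'os, Major and Tusn\'ady for $d=1$ and of Tusn\'ady for $d=2$ to all $d$. Applications include nearest neighbor graphs, random geometric graphs, and critical points.
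\end{abstract}

\section{Introduction}

Let $\cP_{sg}$, $s\ge2$, be a Poisson process on $\R^d$ with intensity function $sg$, where $g$ is bounded, and let $A\subset\R^d$ be bounded. Many statistics of random graphs and complexes are integrals with respect to a random measure
\begin{equation}\label{mu}
\mu_s:=\sum_{x\in\cP_{sg}\cap A}\xi_s(x,\cP_{sg})\,\delta_x ,
\end{equation}
in which the score $\xi_s(x,\cP_{sg})$ is usually determined by the points within distance of order $s^{-1/d}$ from $x$. Put $\bar\mu_s:=\mu_s-\E\mu_s$. Under standard assumptions the finite-dimensional distributions of $s^{-1/2}\bar\mu_s$ are asymptotically normal \cite{BY,Pe}, with rates given in \cite{LSY,PW,SY,TY}.

Our starting point is the work of Schulte and Yukich \cite{SY}. For a vector of $m$ such statistics they obtain the rate $s^{-1/2}$ if the approximating Gaussian vector has the exact covariance matrix, and the rate $s^{-1/d}$ if it has the limiting one. Their constants grow polynomially in $m$ and, for non-smooth test functions, involve the inverse of the covariance matrix.

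Kolmogorov--Smirnov statistics and scan statistics, on the other hand, examine $\mu_s$ on infinitely many strongly overlapping sets. One would therefore like to replace the whole of $\bar\mu_s$ by a Gaussian process without losing the rate $s^{-1/2}$. We show that this is possible up to logarithmic factors. There is a centered Gaussian process $G_s$ with the covariance of $\mu_s$ such that, with high probability,
\begin{equation}\label{intro}
\sup_{B}|\bar\mu_s(B)-G_s(B)|\le C(\log s)^{d+\beta+5/2}
\end{equation}
(see Theorem \ref{thm:boxes}). The supremum runs over all axis-parallel boxes, and $\beta$ describes the growth of the moments of the scores, with $\beta=0$ for bounded scores. Note that $\bar\mu_s(B)$ itself is typically of order $\sqrt s$.

The question is a classical one even for constant scores. For the counting measure of $n$ independent uniform points, Koml\'os, Major and Tusn\'ady \cite{KMT} obtained the error $\log n$ for $d=1$, and Tusn\'ady \cite{Tu} obtained $(\log n)^2$ for $d=2$. For $d\ge3$, every earlier bound we know of is a positive power of $n$. Up to logarithms, the error is $n^{1/2-1/(2d)}$ in \cite{Ma,Rio94} and $n^{5/12}$ in \cite{Rio96}; see \cite{CY} for a recent account. Theorem \ref{thm:iid} gives $(\log n)^{d+3/2}$ for every $d$ and every distribution. Under dependence, rates of Koml\'os--Major--Tusn\'ady type are available for sequences \cite{BLW}, whereas the results for random fields that we know of, such as \cite{BMo}, have polynomial errors.

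These results come from a single coupling theorem, Theorem \ref{thm:general}. For a sum $F$ of $n$ independent centered vectors of length at most one in $\R^m$ and for $p\ge2$, it provides one Gaussian vector $N$ with the covariance of $F$ such that
\begin{equation}\label{introiid}
\big(\E|\langle u,F-N\rangle|^p\big)^{1/p}\le Cp\sqrt{\log(2n)}\qquad\text{for all unit vectors }u,
\end{equation}
where $C$ is absolute. The closest earlier bounds are those of Zhai \cite{Zh} and of Eldan, Mikulincer and Zhai \cite{EMZ}. For identically distributed summands, the latter gives $\E|F-N|^2\le Cm\log(2n)$, which is \eqref{introiid} for $p=2$ on average over $u$. Control of every direction allows us to use the factorizations of set systems developed in discrepancy theory \cite{MNT}. In this respect \eqref{introiid} plays the part that Banaszczyk's theorem \cite{Ban} plays there.

To construct the coupling we add Gaussian noise gradually and integrate the resulting velocity field. This idea comes from \cite{OV,LNP}. Estimating the velocity by exchangeable pairs and Hermite expansions is due to Bonis \cite{Bo} and was developed further by Fang and Koike \cite{FK}. We add two ingredients. The first is a directional estimate for anisotropic noise, in which neither $m$ nor the smallest eigenvalue of the covariance matrix appears (Proposition \ref{prop:velocity}). The second is an interpolation in which each eigendirection receives noise at its own speed.

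We do not obtain the best powers of the logarithms, as \cite{KMT,Tu} show for $d\le2$. Binomial input is treated only for empirical processes, not for scores which depend on the other points.

Section \ref{sec:main} contains the main results and discusses their optimality. Section \ref{sec:appl} applies them to random graphs and critical points. The general coupling theorem is established in Section \ref{sec:general}, and the main results are deduced from it in Section \ref{sec:proofs}. Section \ref{sec:velocity} is devoted to the velocity estimate.

\section{Main results}\label{sec:main}

\subsection{Notation and definitions}

We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|_{op}$ for the operator norm, and $\|X\|_p:=(\E|X|^p)^{1/p}$. The order on symmetric matrices is denoted by $\succeq$. Constants $C,c>0$ may change from line to line.

\medskip\noindent{\bf Marked Poisson processes and scores.}
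Fix $d\ge1$, a bounded measurable $g:\R^d\to[0,\infty)$, a bounded Borel set $A$, and a probability space $\mathbb M$ of marks. The points of $\cP_{sg}$ carry independent marks. We write $\wx$ for a marked point at $x$, and $\widehat B:=B\times\mathbb M$ for $B\subseteq\R^d$. A score $\xi_s(\wx,\mathcal M)\in\R^m$ is a measurable function of a marked point and a marked configuration, with the convention $\xi_s(\wx,\mathcal M)=\xi_s(\wx,\mathcal M\cup\{\wx\})$. Put
$$
H_s:=\sum_{\wx\in\cP_{sg}\cap\widehat A}\xi_s(\wx,\cP_{sg}),\qquad \bar H_s:=H_s-\E H_s .
$$
For $m=1$ we define $\mu_s$ as at \eqref{mu} and put $\langle\bar\mu_s,f\rangle:=\int f\,d\bar\mu_s$.

\medskip\noindent{\bf Stabilization and moment conditions.}
Let $B(x,r)$ be the closed ball of radius $r$ around $x$. We assume that there are $C_{stab},c_{stab},C_{mom}>0$ and $\beta\ge0$ such that, for all $s\ge2$ and all $x\in A$ equipped with an independent random mark,
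\begin{align}
\PP\big(\xi_s(\wx,\cP_{sg})\ne\xi_s(\wx,\cP_{sg}\cap\widehat B(x,r))\big)&\le C_{stab}\exp(-c_{stab}sr^d),&& r>0,\label{stab}\\
\|\xi_s(\wx,\cP_{sg})\|_q&\le C_{mom}\,q^\beta,&& q\ge1.\label{mom}
\end{align}
These four constants, together with $d$, $A$ and $\|g\|_\infty$, are called the \emph{model parameters}. They do not include $m$.

\medskip\noindent{\bf Couplings.}
Gaussian variables are constructed on an extension of the probability space. We repeatedly use the transfer theorem \cite[Theorem 6.10]{Ka}: if $(X,Y)$ is a random pair with $Y$ taking values in a Polish space, and if $X'$ has the law of $X$, then on an extension there is a $Y'$ such that $(X',Y')$ has the law of $(X,Y)$.

\medskip\noindent{\bf Boxes and the factorization norm.}
Let $\cR$ be the class of boxes $\{x\in\R^d:a_j<x_j\le b_j,\ j\le d\}$ with $-\infty\le a_j<b_j\le\infty$. A \emph{factorization} of a finite family $\cF$ of bounded measurable functions consists of a measurable map $\varphi$ into some Euclidean space and vectors $u_f$ such that $f(x)=\langle u_f,\varphi(x)\rangle$ for all $f\in\cF$ and all $x$. The factorization norm is
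$$
\gamma(\cF):=\inf\ \max_{f\in\cF}|u_f|\ \sup_x|\varphi(x)|,
$$
the infimum being taken over all factorizations.

\subsection{Statements of the main results}

\begin{theo}\label{thm:vector}
Let the scores take values in $\R^m$ and satisfy \eqref{stab} and \eqref{mom}. For all $s\ge2$ and $p\ge\max\{2,\log s\}$ there is a centered Gaussian vector $N_s$ with the covariance matrix of $H_s$ such that
$$
\PP\Big(|\langle u,\bar H_s-N_s\rangle|>c_1|u|\,p^{\beta+2}\sqrt{\log s}\Big)\le e^{-p},\qquad u\in\R^m .
$$
The constant $c_1$ depends only on the model parameters.
\end{theo}

\begin{coro}\label{cor:finite}
Let the scores be real-valued and satisfy \eqref{stab} and \eqref{mom}, and let $\cF$ be a finite family of bounded measurable functions on $A$. For all $s\ge2$ and $p\ge\max\{2,\log s,\log\#\cF\}$ there is a centered Gaussian vector $(G_s(f))_{f\in\cF}$ with the covariance of $(\langle\bar\mu_s,f\rangle)_{f\in\cF}$ such that
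$$
\PP\Big(\max_{f\in\cF}|\langle\bar\mu_s,f\rangle-G_s(f)|>c_2\,\gamma(\cF)\,p^{\beta+2}\sqrt{\log s}\Big)\le e^{-p}.
$$
The constant $c_2$ depends only on the model parameters.
\end{coro}

\begin{theo}\label{thm:boxes}
Let the scores be real-valued and satisfy \eqref{stab} and \eqref{mom}, and let $a>0$. For all $s\ge2$ there is a centered Gaussian process $(G_s(B))_{B\in\cR}$ with the covariance of $(\mu_s(B))_{B\in\cR}$ such that
$$
\PP\Big(\sup_{B\in\cR}|\bar\mu_s(B)-G_s(B)|>c_3(\log s)^{d+\beta+5/2}\Big)\le s^{-a}.
$$
The constant $c_3$ depends only on $a$ and the model parameters.
\end{theo}

Next let $X_1,X_2,\ldots$ be independent with common law $\Q$, and put $S_n(B):=\sum_{i\le n}(\one\{X_i\in B\}-\Q(B))$. A \emph{$\Q$-bridge} is a centered Gaussian process $\BB$ with $\E\,\BB(B)\BB(B')=\Q(B\cap B')-\Q(B)\Q(B')$.

\begin{theo}\label{thm:iid}
\begin{itemize}
\item[(a)] Let $\Q$ be any probability measure on $\R^d$ and let $a>0$. For all $n\ge2$ there is a $\Q$-bridge $\BB$ such that
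$$
\PP\Big(\sup_{B\in\cR}|S_n(B)-\sqrt n\,\BB(B)|>c_4(\log n)^{d+3/2}\Big)\le n^{-a},
$$
where $c_4$ depends only on $d$ and $a$.
\item[(b)] For $\Q$ as in (a) there are independent $\Q$-bridges $\BB_1,\BB_2,\ldots$ such that, almost surely,
$$
\sup_{B\in\cR}\Big|S_n(B)-\sum_{i\le n}\BB_i(B)\Big|=O\big((\log n)^{d+5/2}\big),\qquad n\to\infty .
$$
\item[(c)] Let $\mathcal C$ be a countable class of measurable subsets of an arbitrary measurable space. Suppose that there are $C_0\ge1$ and $\nu>1$ such that, for every probability measure $Q$ and every $\varepsilon\in(0,1]$, the class $\mathcal C$ contains an $\varepsilon$-net of size at most $C_0\varepsilon^{-\nu}$ for the distance $Q(B\triangle B')$. Then for every $\Q$ and $n\ge2$ there is a $\Q$-bridge $\BB$ with
$$
\E\sup_{B\in\mathcal C}|S_n(B)-\sqrt n\,\BB(B)|\le c_5\,n^{1/2-1/(2\nu)}(\log n)^{3/2},
$$
where $c_5$ depends only on $C_0$ and $\nu$.
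\end{itemize}
\end{theo}

\noindent{\em Remarks.} (i) (Comparison with \cite{SY}.) Apply Theorem \ref{thm:vector} to the vectors of an orthonormal basis. With probability at least $1-1/s$, the vectors $s^{-1/2}\bar H_s$ and $s^{-1/2}N_s$ are then within distance $C\sqrt{m/s}\,(\log(ms))^{\beta+5/2}$. For fixed $m$ this is the rate of \cite[Theorem 2.2]{SY} up to logarithms. That theorem is not superseded, since it has no logarithmic factor and needs only moments of order greater than six. In our results $m$ may be much larger than $s$, and no lower bound on variances is required.

\smallskip\noindent(ii) (Vapnik--Chervonenkis classes.) By \cite{Ha}, part (c) applies to all countable classes of VC dimension at most $\nu$. Disregarding logarithms, the normalized rate is $n^{-1/(2\nu)}$, compared with $n^{-1/(2+10\nu)}$ in \cite{BeM}.

\smallskip\noindent(iii) (Dependence on $p$ and $a$.) The couplings depend on the parameter $p$ or $a$ which fixes the exceptional probability. They do not depend on $u$, $f$ or $B$.

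\subsection{Optimality of rates}

An error of order $\log n$ cannot be avoided even for $d=1$ \cite{KMT}. For $d\ge2$, a power of $n$ is necessary if boxes are replaced by Euclidean balls \cite{Be}. We now show that the exact covariance and the factorization norm are both essential.

Let $A=(0,1]^d$. Suppose that there are $c_0\ge0$ and an even function $\psi$ with $\int(1+|x|)|\psi(x)|\,dx<\infty$ such that, for all $s\ge2$ and all bounded measurable $f$ vanishing off $A$,
\begin{equation}\label{stationary}
\Var\langle\bar\mu_s,f\rangle=s\,c_0\int f^2\,dx+s^2\iint f(x)f(y)\psi(s^{1/d}(x-y))\,dx\,dy .
\end{equation}
The Mecke formula gives a variance of this form when $g\equiv1$ and the scores are rescaled and translation invariant. The limiting variance is $\sigma^2:=c_0+\int\psi$. A \emph{white noise} is a centered Gaussian process $\WW$ for which $\E\,\WW(B)\WW(B')$ is the volume of $B\cap B'$.

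\begin{prop}\label{prop:white}
Let $d\ge2$ and $s\ge2$.
\begin{itemize}
\item[(a)] Assume \eqref{stab}--\eqref{stationary} and let $a>0$. There is a white noise $\WW$ such that, with probability at least $1-s^{-a}$,
$$
\sup_{B\in\cR,\,B\subseteq A}|\bar\mu_s(B)-\sigma\sqrt s\,\WW(B)|\le c_6\,s^{1/2-1/(2d)}\sqrt{\log s},
$$
where $c_6$ does not depend on $s$.
\item[(b)] Let $g\equiv1$ and let $\xi_s(x,\cP_{sg})$ count the other points in $B(x,s^{-1/d})$. Then \eqref{stab}--\eqref{stationary} hold. For every coupling with a white noise, the supremum in (a) exceeds $c_7s^{1/2-1/(2d)}$ with probability at least $c_7$, where $c_7>0$ depends only on $d$.
\end{itemize}
\end{prop}

Now let $\cF$ be a family of $m$ functions on $\{1,\ldots,n\}$. For $T\subseteq\{1,\ldots,n\}$ let $e(T)$ be the infimum of $\E\max_{f\in\cF}|\sum_{i\in T}f(i)(\epsilon_i-Z_i)|$ over all couplings of a vector $(\epsilon_i)$ of independent uniform signs with a standard Gaussian vector $(Z_i)$.

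\begin{prop}\label{prop:gamma}
There are absolute constants $c,C>0$ such that
$$
\frac{c\,\gamma(\cF)}{\log(2m)}\le\max_Te(T)\le C\,\gamma(\cF)\log(2m)\sqrt{\log(2n)} .
$$
\end{prop}

\section{Applications}\label{sec:appl}

Let $d\ge2$, let $A$ be a convex body, and let $g$ be bounded away from zero on $A$ and vanish elsewhere. We consider the following scores, whose precise definitions are in \cite[Section 3]{SY}.

\medskip\noindent{\bf a. Nearest neighbor graphs.} In the $k$-nearest neighbors graph, take the indicator that $x$ has a given degree or, for colored points, half the number of edges at $x$ joining two points of a given color. Here $\beta=0$. Alternatively, take the contribution of $x$ to the sum of the $q$th powers of the edge lengths, multiplied by $s^{q/d}$. Here $\beta=q/d$.

\medskip\noindent{\bf b. Random geometric graphs.} For radii $r_s$ with $\sup_ssr_s^d<\infty$, take the scores counting components of a given size or vertices of a given degree, with $\beta=0$. Alternatively, take the score counting copies of a connected graph on $k$ vertices, with $\beta=k-1$.

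\medskip\noindent{\bf c. Critical points.} Take the score counting index $k$ critical points of the distance function, with $\beta=k$.

\begin{theo}
With these values of $\beta$, the scores in a.--c.\ satisfy the conclusions of Corollary \ref{cor:finite} and Theorem \ref{thm:boxes}.
\end{theo}

\begin{proof}
By \cite[Section 3]{SY}, each score has a radius of stabilization $R_s$ with three properties. The score is unchanged if the configuration is restricted to $B(x,R_s)$; the event $\{R_s\le r\}$ is unchanged if it is restricted to $B(x,r)$; and $\PP(R_s\ge r)\le Ce^{-csr^d}$. On $\{R_s\le r\}$, restriction to $B(x,r)$ therefore changes neither $R_s$ nor the score. This gives \eqref{stab}.

The scores with $\beta=0$ are bounded. Each of the others is at most $CV^\beta$ for a random variable $V$ with $\PP(V>t)\le Ce^{-ct}$, which implies \eqref{mom}. For edge lengths, $V$ is $s$ times the $d$th power of the largest distance from $x$ to one of its $k$ nearest neighbors. Its tail bound holds because a ball of radius $r\le\operatorname{diam}A$ centered in $A$ has intensity measure at least $csr^d$. For subgraphs and critical points, $V$ is the number of points in $B(x,R_s)$. To bound its tail, distinguish the cases $sR_s^d>\varepsilon t$ and $sR_s^d\le\varepsilon t$ for a small $\varepsilon$, and use the Poisson tail bound in the second case.
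\end{proof}

\noindent{\em Remark.} Consider the scan statistic $\sup_B|\bar\mu_s(B)|/\sqrt{\Var\mu_s(B)}$ over all boxes with $\Var\mu_s(B)\ge v$. With probability at least $1-s^{-a}$ it differs from its Gaussian counterpart by at most $c_3(\log s)^{d+\beta+5/2}/\sqrt v$. This bound tends to zero already when $v$ is a sufficiently large power of $\log s$, whatever the shapes of the boxes.

\section{Strong normal approximation of local functionals of independent random variables}\label{sec:general}

Let $\omega=(\omega_1,\ldots,\omega_n)$ have independent components with values in arbitrary measurable spaces, and let $\omega'$ be an independent copy. Let $\omega^i$ be $\omega$ with $\omega_i$ replaced by $\omega_i'$, and put $\Delta_ih:=h(\omega^i)-h(\omega)$. We consider a centered functional $F=F(\omega)\in\R^m$ satisfying the following conditions.
\begin{itemize}
\item[(A1)] $|\Delta_iF|\le b$ for all $i$, where $b>0$.
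\item[(A2)] For each $i$ there is a set $V_i\ni i$ such that $\Delta_iF$ is a function of $(\omega_j)_{j\in V_i}$ and $\omega_i'$. Moreover, $\{1,\ldots,n\}$ can be partitioned into $K$ classes such that $V_i\cap V_j=\emptyset$ for distinct $i,j$ in the same class.
\end{itemize}
Sums of independent vectors satisfy (A2) with $K=1$. We denote the covariance matrix of $F$ by $\Sigma$.

\begin{theo}\label{thm:general}
Assume (A1) and (A2), and let $p\ge2$. There is a centered Gaussian vector $N$ with covariance matrix $\Sigma$ such that
$$
\|\langle u,F-N\rangle\|_p\le C\,p\,b\sqrt{K\log(2n)}\;|u|,\qquad u\in\R^m,
$$
where $C$ is an absolute constant.
\end{theo}

Let $Z$ be a standard Gaussian vector in $\R^m$, independent of $(\omega,\omega')$. The main ingredient of the proof is the next estimate, which is established in Section \ref{sec:velocity}. Its left-hand side would vanish if $F$ were Gaussian.

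\begin{prop}\label{prop:velocity}
Assume (A1) and (A2), and let $p\ge2$ satisfy $Kpb^2=1$. Let $\Theta\succeq\Id$ be a symmetric matrix commuting with $\Sigma$. Then, for all $w\in\R^m$,
$$
\Big\|\E\big[\langle w,F-\Sigma\Theta^{-1/2}Z\rangle\,\big|\,F+\Theta^{1/2}Z\big]\Big\|_p
\le C\sqrt p\,\big(\|\Theta^{-1}\|_{op}^{1/2}+\|\Sigma\Theta^{-3}\|_{op}^{1/2}\big)\,|(\Sigma+\Id)^{1/2}w|,
$$
where $C$ is an absolute constant.
\end{prop}

We also need the superposition principle \cite[Theorem 8.2.1]{AGS}. Let $(\pi_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\R^m$. Suppose that $\partial_t\pi_t+\operatorname{div}(v_t\pi_t)=0$ in the sense of distributions, for a Borel vector field $v$ with $\int_0^T\!\int|v_t|^2\,d\pi_t\,dt<\infty$. Then there is a process $(\widetilde Y_t)$ with absolutely continuous paths such that $\widetilde Y_t$ has law $\pi_t$ for all $t$ and $\widetilde Y_T-\widetilde Y_0=\int_0^Tv_t(\widetilde Y_t)\,dt$.

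\begin{proof}[Proof of Theorem \ref{thm:general}]
After dividing $F$ by $b\sqrt{Kp}$, we may assume that $Kpb^2=1$. We then have to prove the bound $C\sqrt{p\log(2n)}\,|u|$. The Efron--Stein inequality gives $\|\Sigma\|_{op}\le nb^2/2$, so that $\Lambda:=\max\{1,\|\Sigma\|_{op}\}\le n$.

\smallskip\emph{Step 1: the interpolation.} For $\lambda,t\ge0$ put $\bar\lambda:=\max\{1,\lambda\}$ and
$$
\vartheta_t(\lambda):=\max\big\{1,\ (t^2\bar\lambda)^{1/3},\ t\big\},\qquad
\ell_t(\lambda):=\Big(\frac{\lambda+1}{\lambda+\vartheta_t(\lambda)}\Big)^{1/2}.
$$
The matrices $\Theta_t:=\vartheta_t(\Sigma)$ and $L_t:=\ell_t(\Sigma)$ are invertible and commute with each other and with $\Sigma$. They are locally Lipschitz in $t$ and differentiable except at finitely many $t$. By construction $\Theta_t\succeq\Id$ and
\begin{equation}\label{schedule}
\|\Theta_t^{-1}\|_{op}^{1/2}+\|\Sigma\Theta_t^{-3}\|_{op}^{1/2}\le t^{-1/2}+t^{-1},\qquad t>0 .
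\end{equation}
Define
$$
Y_t:=L_t\big(F+\Theta_t^{1/2}Z\big).
$$
Then $Y_0=F+Z$, and $Y_t\to Y_\infty:=(\Sigma+\Id)^{1/2}Z$ in $L^p$ as $t\to\infty$. Fix $T$ with $\|Y_T-Y_\infty\|_p\le1$.

Differentiating the identity $(L_t\Theta_t^{1/2})^2+L_t^2\Sigma=\Sigma+\Id$ shows that the derivative of $L_t\Theta_t^{1/2}$ is $-\dot L_t\Sigma\Theta_t^{-1/2}$. Hence
$$
\dot Y_t=\dot L_t\big(F-\Sigma\Theta_t^{-1/2}Z\big).
$$
Put $v_t(y):=\E[\dot Y_t\mid Y_t=y]$. Given $F$, the vector $Y_t$ has a positive Gaussian density, so Bayes' formula provides a version of $v$ which is jointly Borel. For smooth compactly supported $f$ and almost all $t$,
$$
\frac d{dt}\E f(Y_t)=\E\langle\nabla f(Y_t),v_t(Y_t)\rangle .
$$
Also, $\E|v_t(Y_t)|^2\le\E|\dot Y_t|^2$ is bounded on $[0,T]$. The superposition principle therefore applies to the laws of the $Y_t$. By Minkowski's inequality, the resulting process, which does not depend on $u$, satisfies
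\begin{equation}\label{flow}
\|\langle u,\widetilde Y_T-\widetilde Y_0\rangle\|_p\le\int_0^\infty\|\langle u,v_t(Y_t)\rangle\|_p\,dt .
\end{equation}

\smallskip\emph{Step 2: integrating the velocity.} Conditioning on $Y_t$ is the same as conditioning on $F+\Theta_t^{1/2}Z$. Thus Proposition \ref{prop:velocity} with $w=\dot L_tu$, together with \eqref{schedule}, gives
\begin{equation}\label{speed}
\|\langle u,v_t(Y_t)\rangle\|_p\le\frac{C\sqrt p}{t}\,|\phi_t(\Sigma)u|,
\end{equation}
where
$$
\phi_t(\lambda):=(1+\sqrt t)\sqrt{\lambda+1}\,|\dot\ell_t(\lambda)|
=(1+\sqrt t)\,\frac{(\lambda+1)\,\dot\vartheta_t(\lambda)}{2(\lambda+\vartheta_t(\lambda))^{3/2}} .
$$
In the three ranges below, $\vartheta_t(\lambda)$ equals $1$, $(t^2\bar\lambda)^{1/3}$ and $t$, respectively. Using $\lambda+\vartheta_t\ge\lambda+1$ in the second range and $\lambda+\vartheta_t\ge t$ in the third, we find
$$
\phi_t(\lambda)\le
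\begin{cases}
0,& t<\bar\lambda^{-1/2},\\
(t^2\bar\lambda)^{-1/6}+(t/\bar\lambda)^{1/6},& \bar\lambda^{-1/2}<t<\bar\lambda,\\
2\bar\lambda/t,& t>\bar\lambda .
\end{cases}
$$
Consequently $\int_0^\infty\phi_t(\lambda)^2\,dt/t\le2(\frac32+3)+2=11$ for every $\lambda$. Expanding $u$ in an eigenbasis of $\Sigma$ yields
$$
\int_0^\infty|\phi_t(\Sigma)u|^2\,\frac{dt}t\le11\,|u|^2 .
$$
Furthermore, $\phi_t(\Sigma)=0$ for $t<\Lambda^{-1/2}$, and $\|\phi_t(\Sigma)\|_{op}\le2\Lambda/t$ for $t>\Lambda$. The Cauchy--Schwarz inequality on $[\Lambda^{-1/2},\Lambda]$ now gives
$$
\int_0^\infty|\phi_t(\Sigma)u|\,\frac{dt}t\le\big(\sqrt{17\log\Lambda}+2\big)|u| .
$$
By \eqref{speed}, the right-hand side of \eqref{flow} is at most $C\sqrt{p\log(2n)}\,|u|$.

\smallskip\emph{Step 3: removing the noise.} The vector $Y_\infty$ has the law of $N+Z'$, where $N$ is centered Gaussian with covariance $\Sigma$ and $Z'$ is an independent standard Gaussian vector. Using the transfer theorem, we join the four couplings
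$$
(F,F+Z),\qquad(\widetilde Y_0,\widetilde Y_T),\qquad(Y_T,Y_\infty),\qquad(N+Z',N)
$$
along their common marginals. In the direction $u$, the first and the last have $L^p$-error at most $\sqrt p\,|u|$, and the third at most $|u|$. The second was bounded in Step 2. The triangle inequality completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:vector}]
Let $q:=Lp$, where the constant $L\ge1$ is fixed below; until then no constant depends on $L$. Put $r:=(q/s)^{1/d}$ and $Q_z:=r(z+[0,1)^d)$, $z\in\mathbb Z^d$. The restrictions $\omega_z:=\cP_{sg}\cap\widehat Q_z$ are independent, and at most $Cs$ of the cubes meet $A$. Define
$$
U_z:=\sum_{\wx\in\omega_z\cap\widehat A}\xi_s\big(\wx,\cP_{sg}\cap\widehat B(x,r)\big),\qquad
H':=\sum_zU_z\one\{|U_z|\le b_0\},
$$
where $b_0:=(2\|g\|_\infty+1)q\cdot eC_{mom}q^\beta$. Each $U_z$ depends only on the $\omega_{z'}$ with $\|z'-z\|_\infty\le1$. So $H'-\E H'$ is a function of at most $Cs$ of the $\omega_z$ and satisfies (A1) with $b=2\cdot3^db_0$. It satisfies (A2) with $V_z=\{z':\|z'-z\|_\infty\le2\}$ and the $K=5^d$ residue classes modulo $5$. Theorem \ref{thm:general} provides a centered Gaussian vector $N'$ with the covariance of $H'$ and
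\begin{equation}\label{Hprime}
\|\langle u,H'-\E H'-N'\rangle\|_p\le Cp\,q^{\beta+1}\sqrt{\log s}\,|u|,\qquad u\in\R^m.
\end{equation}

The remainder $H'':=H_s-H'$ vanishes unless one of the following occurs:
\begin{itemize}
\item the score of some $\wx\in\cP_{sg}\cap\widehat A$ changes upon restriction to $\widehat B(x,r)$;
\item the score of some such point has norm greater than $eC_{mom}q^\beta$;
\item a cube meeting $A$ contains more than $(2\|g\|_\infty+1)q$ points.
\end{itemize}
For the first two events we use the Mecke formula, together with \eqref{stab} and with \eqref{mom} and Markov's inequality, respectively. For the third we use the Poisson tail bound. This gives $\PP(H''\ne0)\le Cse^{-cq}$.

Let $M$ be the number of points in $\widehat A$. Since $|H_s|^4\le M^3\sum|\xi_s|^4$, the Mecke formula and the Cauchy--Schwarz inequality give $\|H_s\|_4\le Cs$. Moreover, $|H'|\le Csb_0$. Hence
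$$
\|H''\|_2\le\|H''\|_4\,\PP(H''\ne0)^{1/4}\le Cs\,q^{\beta+1}(se^{-cq})^{1/4}.
$$
As $s\le e^{q/L}$ and $q\ge2L$, we can fix $L$ so that $\|H''\|_2\le1$ and $\PP(H''\ne0)\le e^{-p}/3$.

By transfer, choose $N''$ such that $(N',N'')$ is centered Gaussian with the covariance of $(H',H'')$. Then $N_s:=N'+N''$ has the covariance of $H_s$. On $\{H''=0\}$,
$$
\bar H_s-N_s=(H'-\E H'-N')-\E H''-N'' .
$$
Here $|\E H''|\le1$ and $\|\langle u,N''\rangle\|_p\le\sqrt p\,|u|$. The assertion follows from \eqref{Hprime} and the bound $\PP(|X|>e^2\|X\|_p)\le e^{-2p}\le e^{-p}/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Choose a factorization with $|\varphi|\le1$ and $|u_f|\le2\gamma(\cF)$. The scores $\xi_s(\wx,\cdot)\varphi(x)$ satisfy \eqref{stab} and \eqref{mom} with the same constants. Apply Theorem \ref{thm:vector} to them with $2p$ in place of $p$, put $G_s(f):=\langle u_f,N_s\rangle$, and take a union bound over $f$.
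\end{proof}

For $J\ge1$ let $\Gamma_J:=2^{-J}\{0,\ldots,2^J\}^d$. For $y\in[0,1]^d$ put $O_y:=\prod_j(0,y_j]$, and let $[y]\in\Gamma_J$ be obtained by rounding each coordinate down. The following factorization is standard; see \cite{MNT}.

\begin{lemm}\label{lem:dyadic}
The family $\{\one_{O_y}:y\in\Gamma_J\}$ on $(0,1]^d$ has factorization norm at most $(J+1)^d$.
\end{lemm}

\begin{proof}
Let $\varphi(x):=(\one_D(x))_D$, where $D$ runs over the products of intervals $(k2^{-j},(k+1)2^{-j}]\subseteq(0,1]$ with $0\le j\le J$. Each $x$ lies in exactly $(J+1)^d$ of these sets. By binary expansion, each $O_y$ with $y\in\Gamma_J$ is a disjoint union of at most $(J+1)^d$ of them.
\end{proof}

To pass from the grid to all boxes we use three facts. First, the indicator of a box in $(0,1]^d$ is a signed sum of $2^d$ indicators $\one_{O_y}$. So it suffices to treat the sets $O_y$ and to extend Gaussian processes by the same sums. Second, $O_y\setminus O_{[y]}$ is covered by $d$ of the $d2^J$ \emph{slabs} $\{x\in(0,1]^d:k2^{-J}<x_j\le(k+1)2^{-J}\}$. Third, let $G$ be a centered Gaussian process with $\|G(O_y)-G(O_{y'})\|_2\le\kappa|y-y'|^{1/2}$. By Kolmogorov's criterion it has a continuous version, and
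\begin{equation}\label{modulus}
\E\sup_{y\in[0,1]^d}|G(O_y)-G(O_{[y]})|\le C_d\,\kappa\,2^{-J/4}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:boxes}]
We assume that $A\subseteq(0,1]^d$; otherwise one translates and dilates the grid. Let $J:=\lceil L\log s\rceil$ for a large constant $L$. Apply Corollary \ref{cor:finite} and Lemma \ref{lem:dyadic}, with $p$ a large multiple of $\log s$. We obtain a Gaussian vector $(G_s(O_y))_{y\in\Gamma_J}$ with the right covariance such that, with probability at least $1-s^{-a}/4$,
$$
\max_{y\in\Gamma_J}|\bar\mu_s(O_y)-G_s(O_y)|\le C(\log s)^{d+\beta+5/2}.
$$

With $M$ as above, $\mu_s(B)^2\le M\sum\one_B(x)\xi_s^2$. So the Mecke formula gives $\E\mu_s(B)^2\le Cs^2\operatorname{Vol}(B)$ for all Borel sets $B$. Thus \eqref{modulus} applies with $\kappa=Cs$, and by transfer we extend $G_s$ to a continuous process with the covariance of $(\mu_s(O_y))_{y\in[0,1]^d}$. Except with probability $Cs2^{-J/4}$, rounding $y$ changes this process by at most $1$.

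Except with probability $Cs^22^{-J}$, no slab contains two points of $\cP_{sg}$. By \eqref{mom} and the Mecke formula, all scores in $\mu_s$ are at most $C(\log s)^\beta$ in absolute value, except with probability $s^{-a}/4$. The expected total variation of $\mu_s$ on a slab is at most $Cs2^{-J}$. Outside the exceptional events we therefore have $|\bar\mu_s(O_y)-\bar\mu_s(O_{[y]})|\le C(\log s)^\beta$ for all $y$. For large $L$ the four exceptional probabilities add up to at most $s^{-a}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
Let $\cF$ be a finite family, and let $W_1,\ldots,W_n$ be independent, not necessarily identically distributed. Apply Theorem \ref{thm:general} with $K=1$ to $\sum_i(\varphi(W_i)-\E\varphi(W_i))$ for a nearly optimal factorization of $\cF$. For $p\ge\max\{2,\log\#\cF\}$ this gives a centered Gaussian vector $G$ with the covariance of $(\sum_if(W_i))_{f\in\cF}$ such that
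\begin{equation}\label{finiteiid}
\Big\|\max_{f\in\cF}\Big|\sum_{i\le n}\big(f(W_i)-\E f(W_i)\big)-G(f)\Big|\,\Big\|_p\le C\,\gamma(\cF)\,p\sqrt{\log(2n)} .
\end{equation}

(a) Write each coordinate of $X_i$ as its quantile function evaluated at a uniform variable. This maps boxes to boxes, so we may assume that $\Q$ has uniform marginals on $(0,1]^d$. Let $J:=\lceil L\log n\rceil$ for a large constant $L$, and let $p$ be a large multiple of $\log n$. By \eqref{finiteiid}, Lemma \ref{lem:dyadic} and Markov's inequality, the asserted bound holds for all $O_y$, $y\in\Gamma_J$, with probability at least $1-n^{-a}/2$.

Extend $G/\sqrt n$ to a continuous $\Q$-bridge $\BB$. By \eqref{modulus} with $\kappa=C_d$, rounding changes $\sqrt n\,\BB$ by at most $1$, except with probability $C\sqrt n\,2^{-J/4}$. Every slab has $\Q$-measure $2^{-J}$. So, except with probability $dn^22^{-J}$, no slab contains two sample points, and then rounding changes $S_n$ by at most $d+dn2^{-J}$. For large $L$ this proves (a).

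(b) Repeat the argument for the points $W_i:=(i2^{-J},X_i)\in(0,1]^{d+1}$, using Lemma \ref{lem:dyadic} in dimension $d+1$. The Gaussian vector now has the law of $(\sum_{i\le k}\BB_i(O_y))_{k\le n,\,y\in\Gamma_J}$. By transfer we obtain independent continuous bridges $\BB_1,\ldots,\BB_n$. Their rounding errors have total expectation at most $Cn2^{-J/4}$. Hence, with probability at least $1-1/n$,
$$
\max_{k\le n}\sup_{B\in\cR}\Big|S_k(B)-\sum_{i\le k}\BB_i(B)\Big|\le C(\log n)^{d+5/2}.
$$
Apply this independently to consecutive blocks of lengths $n_j:=2^{2^j}$, $j\ge1$. By the Borel--Cantelli lemma, the bound fails in only finitely many blocks. If $k$ lies in block $j\ge2$, then $k\ge\sqrt{n_j}$, and therefore $\sum_{i\le j}(\log n_i)^{d+5/2}\le C(\log k)^{d+5/2}$. This proves (b).

(c) Let $\varepsilon:=n^{-1/\nu}$, and let $\mathcal C_0\subseteq\mathcal C$ be an $\varepsilon$-net for $\Q$ with at most $C_0n$ members. Identifying sets with their indicators, we claim that
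\begin{equation}\label{gammaVC}
\gamma(\mathcal C_0)\le Cn^{1/2-1/(2\nu)} .
\end{equation}
Let $T$ consist of one point from each atom of the finite partition generated by $\mathcal C_0$, and let $Q$ be a probability measure on $T$. Put $J:=\lceil\log_2(1/\varepsilon)\rceil$ and choose $2^{-j}$-nets of $\mathcal C$ for $Q$ as in the hypothesis, $0\le j\le J$. For $B\in\mathcal C_0$ put $B_{J+1}:=B$ and $B_{-1}:=\emptyset$. Let $B_j$ be the element of the $j$th net closest to $B_{j+1}$, with ties broken by a fixed rule.

Then $\one_B$ is the sum of the links $\one_{B_j}-\one_{B_{j-1}}$, $0\le j\le J+1$. At level $j$ there are at most $C_02^{j\nu}$ different links $h$, and each satisfies $\int h^2\,dQ\le2^{1-j}$. Put $t_j:=2^{(j-J)(\nu-1)/4}$. Let $\varphi$ have one coordinate $h/t_j$ for each link $h$ of each level $j$. Let $u_B$ have the entry $t_j$ at the level $j$ link of $B$, and zeros elsewhere. This is a factorization with
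$$
|u_B|^2\le C,\qquad\int|\varphi|^2\,dQ\le C\sum_{j\le J+1}2^{j(\nu-1)}t_j^{-2}\le Cn^{1-1/\nu}.
$$

Now let $\mathcal K\subset\R^T$ be the set of vectors $(|\varphi(x)|^2)_{x\in T}$ arising from factorizations with $\max_B|u_B|\le1$. It is convex, as one sees by taking direct sums with weights $\sqrt t$ and $\sqrt{1-t}$. We have shown that for every $Q$ some element of $\mathcal K$ has $Q$-average at most $D:=Cn^{1-1/\nu}$. So $\mathcal K$ meets $(-\infty,2D)^T$, since otherwise a separating hyperplane would give a $Q$ for which all averages are at least $2D$. Extending the corresponding $\varphi$ to be constant on atoms proves \eqref{gammaVC}.

By \eqref{finiteiid} and \eqref{gammaVC}, the asserted bound holds on $\mathcal C_0$. Extend $G/\sqrt n$ to a $\Q$-bridge on $\mathcal C$. The functions $\one_B-\one_{B'}$ with $\Q(B\triangle B')\le\varepsilon$ are bounded by $1$, have second moments at most $\varepsilon$, and have uniformly polynomial covering numbers. For such a class, \cite[Corollary 5.1]{CCK} gives
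$$
\E\sup_{\Q(B\triangle B')\le\varepsilon}|S_n(B)-S_n(B')|\le C\big(\sqrt{n\varepsilon\log(2/\varepsilon)}+\log(2/\varepsilon)\big).
$$
Dudley's entropy bound gives the same estimate for $\sqrt n\,\BB$. Since $\sqrt{n\varepsilon}=n^{1/2-1/(2\nu)}$, part (c) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:white}]
(a) Put $S(k):=c_0+\int\psi(x)\cos\langle k,x\rangle\,dx$. This function is bounded and continuous, and it is nonnegative because \eqref{stationary} is nonnegative for all $s$ and $f$. Also $S(0)=\sigma^2$. Let $\mathcal T$ be the Fourier multiplier with symbol $\sqrt S$, let $\WW_1$ be an isonormal Gaussian process on $L^2(\R^d)$, and put $f_B:=\one_{s^{1/d}B}$.

By \eqref{stationary}, the process $\WW_1(\mathcal Tf_B)$, indexed by the boxes $B\subseteq A$, has the law of $G_s$. By transfer we may identify the two. Moreover, $\WW(B):=s^{-1/2}\WW_1(f_B)$ is a white noise. We have
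$$
(\sqrt{S(k)}-\sigma)^2\le|S(k)-S(0)|\le\int|\psi(x)|(1-\cos\langle k,x\rangle)\,dx .
$$
Plancherel's theorem therefore gives
$$
\Var\big(G_s(B)-\sigma\sqrt s\,\WW(B)\big)\le\frac12\int|\psi(x)|\int(f_B(y+x)-f_B(y))^2\,dy\,dx\le Cs^{1-1/d}.
$$
A Gaussian union bound over $\Gamma_J$ with $J=\lceil L\log s\rceil$, combined with \eqref{modulus} and Theorem \ref{thm:boxes}, proves (a).

(b) Condition \eqref{stab} is clear, and \eqref{mom} holds with $\beta=1$. Let $h$ be the indicator and $\kappa_d$ the volume of the unit ball. The Mecke formula gives \eqref{stationary} with $c_0=\kappa_d^2+\kappa_d$ and $\psi=(2\kappa_d+1)h+h*h\ge h$. Let $B:=(0,s^{-1/d}]\times(0,1]^{d-1}$ and $\tau^2:=\sigma^2s^{1-1/d}$. Since $s^{1/d}B$ has width one,
$$
\tau^2-\Var\mu_s(B)=\int_{s^{1/d}B}\int_{\R^d\setminus s^{1/d}B}\psi(x-y)\,dy\,dx\ge c\,\tau^2 .
$$
Thus $X:=\bar\mu_s(B)/\tau$ satisfies $\|X\|_2\le1-c$, whereas $X':=\sigma\sqrt s\,\WW(B)/\tau$ is standard normal. If the event $E:=\{|X-X'|>\varepsilon\}$ had probability at most $\varepsilon$, we would get
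$$
\|X\|_2\ge\|X'\one_{E^c}\|_2-\varepsilon\ge1-(3\varepsilon)^{1/4}-\varepsilon .
$$
This is impossible for a sufficiently small $\varepsilon$ depending only on $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gamma}]
For the upper bound, apply \eqref{finiteiid} to $W_i=(i,\epsilon_i)$, $i\in T$, and the functions $(i,\epsilon)\mapsto\epsilon f(i)$. Then use transfer to obtain $(Z_i)$.

For the lower bound, let $D$ be an invertible $k\times k$ submatrix of $(f(i))_{f,i}$ with column set $T$, and let $t>e(T)$. For some coupling we have $\|D(\epsilon-Z)\|_\infty\le2t$ with probability at least $1/2$. On this event $Z\in\R^k$ lies in a fixed union of $2^k$ parallelepipeds, each of volume $(4t)^k/|\det D|$. The density of $Z$ is at most one, so $t\ge|\det D|^{1/k}/16$. It remains to use the theorem of \cite{MNT} that $\gamma(\cF)\le C\log(2m)\max_{k,D}|\det D|^{1/k}$.
\end{proof}

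\section{The velocity estimate}\label{sec:velocity}

In this section we prove Proposition \ref{prop:velocity}. All constants are absolute. We use two classical inequalities, both for $p\ge2$.

The first is Rosenthal's inequality \cite[Theorem 4.1]{Pi}: independent real random variables $X_i$ satisfy
\begin{equation}\label{rosenthal}
\Big\|\sum_i(X_i-\E X_i)\Big\|_p\le C\sqrt p\,\Big(\sum_i\E X_i^2\Big)^{1/2}+Cp\,\Big(\sum_i\E|X_i|^p\Big)^{1/p}.
\end{equation}

For the second, let $h$ be a symmetric tensor of order $k$ on $\R^m$, and let $I_k(h)$ be the corresponding Hermite polynomial of $Z$. The maps $I_k$ are linear and are determined by
$$
\mathcal E(\delta):=\exp\big(\langle\delta,Z\rangle-|\delta|^2/2\big)=1+\sum_{k\ge1}\frac1{k!}I_k(\delta^{\otimes k}),\qquad\delta\in\R^m .
$$
Gaussian hypercontractivity \cite[Theorem 5.10]{Ja} gives
\begin{equation}\label{hyper}
\|I_k(h)\|_p\le p^{k/2}\sqrt{k!}\,|h| .
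\end{equation}

Let $F_i$ be obtained from $F$ by integrating out $\omega_{i+1},\ldots,\omega_n$, and put $D_i:=\Delta_iF_i$. As an average of $\Delta_iF$, the vector $D_i$ has length at most $b$ and is a function of $(\omega_j)_{j\in V_i}$ and $\omega_i'$. Both $D_i$ and $\Delta_iF$ change sign when $\omega_i$ and $\omega_i'$ are interchanged. Part (a) of the next lemma is a martingale form of the covariance identity in \cite{Ch}.

\begin{lemm}\label{lem:cov}
Let $h=h(\omega)$ be bounded and real-valued, and let $w\in\R^m$. Then
\begin{itemize}
\item[(a)] $\E[Fh]=\frac12\sum_i\E[D_i\,\Delta_ih]$;
\item[(b)] $\sum_i\E\langle w,D_i\rangle^2=2\langle w,\Sigma w\rangle$;
\item[(c)] $\sum_i\E\langle w,\Delta_iF\rangle^2\le2K\langle w,\Sigma w\rangle$.
\end{itemize}
\end{lemm}

\begin{proof}
Interchanging $\omega_i$ and $\omega_i'$, and then integrating over $\omega_i'$, gives
$$
\E[D_i\Delta_ih]=-2\E[D_ih]=2\E[(F_i-F_{i-1})h].
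$$
Summation over $i$ proves (a). The choice $h=\langle w,F_i\rangle$ gives $\E\langle w,D_i\rangle^2=2\E\langle w,F_i-F_{i-1}\rangle^2$, and (b) follows from the orthogonality of martingale increments.

For (c), put $f:=\langle w,F\rangle$ and $f^{(i)}:=-\E[\Delta_if\mid\omega]=f-\E[f\mid(\omega_j)_{j\ne i}]$. Then
$$
\tfrac12\E(\Delta_if)^2=\|f^{(i)}\|_2^2=\E[ff^{(i)}].
$$
Within a class $\mathcal I$ of the partition in (A2), the $f^{(i)}$ are independent and centered. Hence
$$
\sum_{i\in\mathcal I}\|f^{(i)}\|_2^2=\E\Big[f\sum_{i\in\mathcal I}f^{(i)}\Big]\le\|f\|_2\Big(\sum_{i\in\mathcal I}\|f^{(i)}\|_2^2\Big)^{1/2},
$$
so that the left-hand side is at most $\|f\|_2^2$. Now sum over the $K$ classes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:velocity}]
Put
$$
Y:=F+\Theta^{1/2}Z,\qquad\rho:=|(\Sigma+\Id)^{1/2}w|,\qquad\alpha_i:=\langle w,D_i\rangle,\qquad\delta_i:=\Theta^{-1/2}\Delta_iF .
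$$
By (A1) and Lemma \ref{lem:cov}(b),
\begin{equation}\label{alpha}
|\alpha_i|\le b\rho,\qquad\sum_i\E\alpha_i^2\le2\rho^2 .
\end{equation}

\smallskip\emph{Step 1: a representation.} Let $\chi:\R^m\to\R$ be bounded and measurable. Apply Lemma \ref{lem:cov}(a) conditionally on $Z$, and then shift the Gaussian measure conditionally on $(\omega,\omega')$. This gives
\begin{align*}
\E[\langle w,F\rangle\chi(Y)]&=\frac12\sum_i\E\Big[\alpha_i\Big(\chi\big(F+\Theta^{1/2}(Z+\delta_i)\big)-\chi(Y)\Big)\Big]\\
&=\frac12\sum_i\E\big[\alpha_i(\mathcal E(\delta_i)-1)\chi(Y)\big].
\end{align*}
Lemma \ref{lem:cov}(a), applied to the coordinates of $F$, also shows that
$$
\langle w,\Sigma\Theta^{-1/2}Z\rangle=\frac12\sum_i\E[\alpha_i\langle\delta_i,Z\rangle\mid Z].
$$
Put $X_i:=\alpha_i(\mathcal E(\delta_i)-1)$. The conditional expectation in the proposition is thus $\frac12\E[T_1+T_2\mid Y]$, where
$$
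T_1:=\sum_i\big(X_i-\E[X_i\mid Z]\big),\qquad
T_2:=\sum_i\E\big[\alpha_i\big(\mathcal E(\delta_i)-1-\langle\delta_i,Z\rangle\big)\,\big|\,Z\big].
$$
By Jensen's inequality it suffices to bound $\|T_1\|_p$ and $\|T_2\|_p$.

\smallskip\emph{Step 2: the term $T_1$.} Let $\eta:=K^{-1/2}\|\Theta^{-1}\|_{op}^{1/2}\le1$. Since $Kpb^2=1$, we have $\sqrt p\,|\delta_i|\le\eta$. For deterministic $\delta$ with $\sqrt p\,|\delta|\le\eta$, inequality \eqref{hyper} gives
\begin{equation}\label{lr}
\|\mathcal E(\delta)-1\|_p\le\sum_{k\ge1}\frac{\eta^k}{\sqrt{k!}}\le3\eta .
\end{equation}
It follows from \eqref{lr} and Fubini's theorem that $\E|X_i|^p\le(3\eta)^p\E|\alpha_i|^p$. Similarly, \eqref{lr} and Minkowski's integral inequality give $\|\E[X_i^2\mid Z]\|_{p/2}\le9\eta^2\E\alpha_i^2$.

Given $Z$, the variables $X_i$ with $i$ in one class $\mathcal I$ are independent. We apply \eqref{rosenthal} conditionally on $Z$ and then take the $L^p$-norm in $Z$:
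$$
\Big\|\sum_{i\in\mathcal I}\big(X_i-\E[X_i\mid Z]\big)\Big\|_p\le C\eta\Big[\sqrt p\,\Big(\sum_{i\in\mathcal I}\E\alpha_i^2\Big)^{1/2}+p\,\Big(\sum_{i\in\mathcal I}\E|\alpha_i|^p\Big)^{1/p}\Big].
$$
Summing over the classes and using H\"older's inequality and \eqref{alpha}, we obtain
$$
\|T_1\|_p\le C\eta\rho\,\big[\sqrt{2pK}+pK^{1-1/p}(2b^{p-2})^{1/p}\big].
$$
As $Kpb^2=1$, the second term in the brackets equals $\sqrt{pK}\,(2p)^{1/p}\le2\sqrt{pK}$. Hence
\begin{equation}\label{T1}
\|T_1\|_p\le C\sqrt p\,\|\Theta^{-1}\|_{op}^{1/2}\rho .
\end{equation}

\smallskip\emph{Step 3: the term $T_2$.} We have
$$
T_2=\sum_{k\ge2}\frac1{k!}I_k(h_k),\qquad h_k:=\sum_i\E[\alpha_i\delta_i^{\otimes k}].
$$
Interchanging $\omega_i$ and $\omega_i'$ reverses the sign of $\alpha_i\delta_i^{\otimes2}$, so $h_2=0$.

Let $k\ge3$. We work in a common orthonormal eigenbasis of $\Sigma$ and $\Theta$. Denote the eigenvalues of $\Theta$ by $\theta_1,\ldots,\theta_m$ and the coordinates of $\Delta_iF$ by $\Delta_{i,j}$. Then
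$$
|h_k|^2=\sum_{j_1,\ldots,j_k}\frac{M_{j_1\ldots j_k}^2}{\theta_{j_1}\cdots\theta_{j_k}},\qquad
M_{j_1\ldots j_k}:=\sum_i\E[\alpha_i\Delta_{i,j_1}\cdots\Delta_{i,j_k}].
$$
The inequality of arithmetic and geometric means gives $(\theta_{j_1}\cdots\theta_{j_k})^{-1}\le\frac1k\sum_l\theta_{j_l}^{-k}$. Since the tensor $M$ is symmetric, it follows that
\begin{equation}\label{amgm}
|h_k|^2\le\sum_{j_1,\ldots,j_k}\theta_{j_1}^{-k}M_{j_1\ldots j_k}^2
=\sum_{j_2,\ldots,j_k}\Big|\sum_i\E\big[\alpha_i\Delta_{i,j_2}\cdots\Delta_{i,j_k}\,\Theta^{-k/2}\Delta_iF\big]\Big|^2 .
\end{equation}
Let $\zeta_i$ be bounded real random variables. Pairing with a unit vector and using the Cauchy--Schwarz inequality and Lemma \ref{lem:cov}(c), we get
$$
\Big|\sum_i\E[\zeta_i\,\Theta^{-k/2}\Delta_iF]\Big|^2\le2K\|\Sigma\Theta^{-k}\|_{op}\sum_i\E\zeta_i^2 .
$$
Insert this into \eqref{amgm} with $\zeta_i=\alpha_i\Delta_{i,j_2}\cdots\Delta_{i,j_k}$. By $\Theta\succeq\Id$, (A1) and \eqref{alpha},
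$$
|h_k|^2\le2K\|\Sigma\Theta^{-3}\|_{op}\sum_i\E\big[\alpha_i^2|\Delta_iF|^{2(k-1)}\big]\le4K\,b^{2(k-1)}\|\Sigma\Theta^{-3}\|_{op}\,\rho^2 .
$$
Finally, $p^{k/2}\sqrt K\,b^{k-1}=\sqrt p\,K^{1-k/2}\le\sqrt p$. So \eqref{hyper} yields
$$
\|T_2\|_p\le\sum_{k\ge3}\frac{p^{k/2}|h_k|}{\sqrt{k!}}\le C\sqrt p\,\|\Sigma\Theta^{-3}\|_{op}^{1/2}\rho .
$$
Together with \eqref{T1}, this proves the proposition.
\end{proof}

\end{document}
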